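\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\co}{\colon\thinspace}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\ze}{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\intr}{int}

\begin{document}

\title{Expanding Thurston maps are subdivision maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{finite subdivision rule, invariant graph, expanding map,
postcritically finite, Thurston map}
\subjclass[2020]{Primary 37F10, 37F20; Secondary 52C20, 57M12}

\begin{abstract}
We prove that every B\"ottcher expanding Thurston map, and in particular
every postcritically finite rational map, is the subdivision map of a
finite subdivision rule. Neither an iterate nor an isotopy is needed. The
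same holds for Thurston maps which are expanding in the sense of Bonk and
Meyer, and these have cellular Markov partitions. It follows that a
Thurston map with no Levy cycle is isotopic to a subdivision map as soon
as one of its iterates is.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

To realize a Thurston map $f$ as the subdivision map of a finite
subdivision rule, one needs a finite connected graph $G$ which contains
the postcritical set and satisfies $f(G)\subseteq G$. Floyd, Parry and
Pilgrim \cite[Theorem 2.6]{fpp} proved that if $f$ is B\"ottcher
expanding, then all sufficiently large iterates of $f$ are isotopic to
subdivision maps. In this paper we remove both the iterate and the
isotopy.

The main result is Theorem~\ref{thm:main}. It says that if $f$ is
B\"ottcher expanding, or expanding in the sense of Bonk and Meyer, then
$f$ itself is the subdivision map of a finite subdivision rule. This
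includes every postcritically finite rational map of degree at least 2.
Any finite forward invariant set can be included among the vertices, and
the invariant graph lies in the Julia set apart from finitely many
internal rays. In Theorem~\ref{thm:isotopy} we deduce exactly which
Thurston maps without Levy cycles are isotopic to subdivision maps. In
Theorem~\ref{thm:markov} we show that for the maps of Bonk and Meyer the
tiles can be made closed disks. We do not decide the isotopy problem for
general maps with Levy cycles. Some of these are subdivision maps, and
some have no iterate isotopic to one \cite[Section 4]{fpp}.

We end the introduction with an account of earlier work. Finite
subdivision rules were defined by Cannon, Floyd and Parry \cite{fsr}.
Graphs invariant under large iterates were constructed by Farrell and
Jones \cite{fj} for expanding maps of surfaces, by Cannon, Floyd and Parry
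\cite{subrat} for postcritically finite rational maps without periodic
critical points, by Bonk and Meyer \cite{bm} for their expanding maps, and
by Gao, Ha\"issinsky, Meyer and Zeng \cite{ghmz} for Sierpi\'nski carpet
maps. Cui, Gao and Zeng did this for all postcritically finite rational
maps in \cite{cgz1}, and in \cite{cgz2} they placed the graph in the Julia
set. Whether the iterate is necessary is Problem 2 of \cite{bm} and the
subject of Conjectures 1.1 and 1.2 of \cite{cgz2}.
Theorem~\ref{thm:main} proves both conjectures. It also extends the main
theorem of \cite{cgz2} to B\"ottcher expanding maps, as asked there.

Graphs invariant under the map itself were known for special classes,
among them polynomials, almost all Latt\`es maps \cite{lattes}, and the
crochet maps of Dudko, Hlushchanka and Schleicher \cite{dhs}. The closest
result to ours is due to Rees \cite[Theorem 1.1]{rees1}. It concerns
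rational maps whose critical points all lie in the Fatou set and whose
Fatou components have disjoint closures which are closed disks. Like Rees,
we start from a graph $\Gamma$ invariant under $f^n$ and modify an
invariant set such as $\Gamma\cup f(\Gamma)\cup\dots\cup f^{n-1}(\Gamma)$,
which need not be a finite graph \cite{rees2}. Our modification is
different from hers. It uses the fact that this set fails to be a graph
only on a totally disconnected invariant set. We enlarge that set to an
isolated one, as Anosov \cite{anosov} does for zero-dimensional hyperbolic
sets, and near it we replace the union by an invariant forest. We also use
the method of lifting a homotopy repeatedly and passing to a limit, which
comes from \cite{fj,subrat,bm}.

\section{Realizability of expanding maps}\label{sec:expanding}

In this section we fix notation, prove seven lemmas and then prove
Theorem~\ref{thm:main}. Let $f\co S^2\to S^2$ be a Thurston map, that is,
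an orientation-preserving branched covering of degree at least 2 with
finite postcritical set $P_f$. Let $P_f^\infty$ be the union of the cycles
which contain critical points. Distances are spherical, and $B(x,r)$ is an
open ball.

\subsection*{Expanding maps}
We call $f$ \emph{expanding} if it is of one of the following two kinds,
and we assume this for the rest of the section.
\begin{itemize}
\item The map $f$ is \emph{B\"ottcher expanding} \cite{bd,fpp}. This means
that lifting by $f$ shortens nonconstant rectifiable curves for some
complete length metric on $S^2\setminus P_f^\infty$, and that the first
return map at each point of $P_f^\infty$ is locally conjugate to a power
map. Rational Thurston maps are of this kind. We set $A=P_f^\infty$.
\item The map $f$ is expanding in the sense of Bonk and Meyer \cite{bm}.
Periodic critical points are allowed. We set $A=\emptyset$.
\end{itemize}
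Both kinds have the following property.
\begin{itemize}
\item[(E)] Every point $x\in S^2\setminus A$ has a neighborhood $U$ such
that the largest diameter of a component of $f^{-k}(U)$ tends to 0 as
$k\to\infty$.
\end{itemize}
For the second kind see \cite[Chapter 6]{bm}. For the first kind, lifting
contracts lengths by a uniform factor outside a small forward invariant
neighborhood of $A$ \cite[Section 2]{fpp}. If $U$ is a small ball about
$x$ in the length metric, then each component of $f^{-k}(U)$ contains just
one preimage of $x$ and is filled by lifts of short paths from $x$. This
gives (E).

The \emph{Julia set} $J$ consists of the points not attracted to $A$. So
$J=S^2$ if $A=\emptyset$. We use these facts from \cite[Section 4]{bd} and
\cite[Section 2]{fpp}; see also \cite[Section 2.2]{dhs}. The set $J$ is a
continuum and $f^{-1}(J)=J$. The components of $S^2\setminus J$, the Fatou
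components, are parametrized by the unit disk $\bbD$ so that $f$ acts by
power maps. These parametrizations extend continuously to
$\overline{\bbD}$. The image of 0 is the \emph{center}, and the images of
closed radii are \emph{rays}.

The first lemma gives the forms of (E) which we need.

\begin{lemma}\label{lemma:shrink}
\begin{enumerate}
\item For an equicontinuous family of paths in a compact subset of
$S^2\setminus A$, the diameters of the lifts under $f^k$ tend to 0
uniformly as $k\to\infty$.
\item The following holds if $\delta>0$ is small enough. For every
$\ze>0$ there are $N\ge1$ and $\eta>0$ such that a connected set $E$ which
meets $J$ has diameter less than $\ze$ whenever either
$\diam f^k(E)<\delta$ for some $k\ge N$ or $\diam f^k(E)<\eta$ for some
$k\ge 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover the compact set by finitely many open sets as in (E). Each path is a
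concatenation of a bounded number of paths, each contained in one of these
sets. This proves statement 1. To get $\delta$ and $N$, use a Lebesgue
number of such a cover of $J$. For each of the finitely many $k<N$ a
suitable $\eta$ exists because $f^k$ is a branched covering, and for
$k\ge N$ it suffices that $\eta\le\delta$.
\end{proof}

Only finitely many nonperiodic Fatou components map to periodic ones, and
their closures miss $A$. Applying statement 1 to their rays, we see that
only finitely many Fatou components have diameter greater than any given
positive number. Their boundaries are locally connected, and so $J$ is
locally connected \cite[Chapter VI]{why}.

\subsection*{Marked points and skeleta}
Fix a finite set $Q\supseteq P_f$ with $f(Q)\subseteq Q$. Let $Q_J=Q\cap J$
and $Q_F=Q\setminus J$. The points of $Q_F$ eventually map into $A$, so
they are the centers of distinct Fatou components. For $q\in Q_F$ choose a
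ray $R_q$ from $q$ so that $f(R_q)=R_{f(q)}$. To do this, take the rays of
angle 0 for $q\in A$ and then lift. We enlarge $Q$ by the set $f^{-1}(S)$,
where $S\subseteq f^{-1}(S)$ is the set of landing points of these rays.
Now $Q_J$ has at least two points. Indeed, $|P_f|\ge2$, which settles the
case $A=\emptyset$. If $A\ne\emptyset$ and $f^{-1}(S)$ were a single point,
then it would be a fixed critical point in $J$, which is impossible.

We fix $\delta<1$ as in Lemma~\ref{lemma:shrink} which is less than
$\dist(J,Q_F)$ and less than the distance between any two points of $Q$. A
set is \emph{small} if its diameter is less than $\delta$.

A \emph{graph} is a finite connected graph in $S^2$ with at least one
edge, regarded as a set. Its \emph{faces} are its complementary
components. Its \emph{leaves} are its points of valence 1, and its
\emph{branch points} are those of valence at least 3. Every graph, and
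every finite disjoint union of graphs, can be made polygonal by a
homeomorphism of $S^2$. We use two more classical facts; see
\cite[Section 61]{kur} and \cite[Chapters V and VIII]{nad}.
\begin{itemize}
\item[(T1)] A locally connected continuum in $S^2$ which separates two
points contains a simple closed curve which separates them.
\item[(T2)] A continuum which is locally connected off a closed totally
disconnected subset is locally connected. Every locally connected
continuum is arcwise connected.
\end{itemize}

A \emph{skeleton} is a graph $H\subseteq J$ which contains $Q_J$ and
separates every two points of $Q_F$. To verify the separation condition
for two points, it suffices to find a loop in $H$ which is essential in
their complement. A skeleton is \emph{reduced} if all of its leaves are in
$Q$. Pruning a skeleton $H$ gives a reduced skeleton, the \emph{core} of
$H$, which contains every graph in $H$ whose leaves are in $Q$. Since
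$f^n$ is locally injective off $f^{-n}(Q)$, we have the following.
\begin{itemize}
\item[(L)] If the leaves of a graph $\Gamma$ are in $Q$ and $f^n(\Gamma)$
is a graph, then the leaves of $f^n(\Gamma)$ are in $Q$.
\end{itemize}

A \emph{chart} of a skeleton $H$ is a small open disk $B$ with a center
$v\in H$ such that $B\cap Q\subseteq\{v\}$ and some homeomorphism
$(B,v)\to(\bbD,0)$ takes $H\cap B$ to a finite union of radii. Every point
of $H$ is the center of a chart. The \emph{tracks} of a homotopy $h$ are
the paths $t\mapsto h(x,t)$. A homotopy is \emph{rel $Q$} if each track is
constant or misses $Q$. Homotopies rel $Q$ lift under the iterates of $f$
to homotopies rel $Q$.

\subsection*{Skeleta invariant under an iterate}
The second lemma converts a skeleton which is almost invariant into one
which is invariant. It will be used twice, and it matters that $\eta$
depends on neither $n$ nor $H$.

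\begin{lemma}\label{lemma:close}
For every $\ze>0$ there is a positive number $\eta<\min\{\ze,\delta\}$
with the following property. Let $n\ge1$, and let $H$ be a skeleton. Let
$h$ be a homotopy rel $Q$ from the inclusion of $H$ to an embedding
$\phi\co H\to f^{-n}(H)$, with tracks of diameter less than $\eta$. Suppose
that for every $x\in H$ either
\begin{enumerate}
\item[(a)] $B(x,\ze)$ is contained in a chart of $H$, or
\item[(b)] the tracks of all points of $H\cap B(x,\ze)$ are constant.
\end{enumerate}
Then there is a reduced skeleton $\Gamma$ with
$f^n(\Gamma)\subseteq\Gamma$.
\end{lemma}
\begin{proof}
Let $g=f^n\circ\phi\co H\to H$. Since $\phi$ fixes $Q_J$, (L) shows that
$g$ maps the core of $H$ into itself. A chart of $H$ which meets the core
is a chart of the core. So we may assume that $H$ is reduced.

Let $\iota_0$ be the inclusion, $\iota_1=\phi$ and $h_0=h$. Inductively,
let $h_{k+1}$ be the lift under $f^n$ of $(x,t)\mapsto h_k(g(x),t)$ which
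starts at $\iota_{k+1}$, and let $\iota_{k+2}$ be the map at which it ends.
Then $f^n\circ\iota_{k+1}=\iota_k\circ g$. Hence $\iota_k$ maps $H$ into
$f^{-nk}(H)\subseteq J$, and it fixes $Q_J$. Define
$\tau_x\co[0,\infty)\to S^2$ by $\tau_x(k+t)=h_k(x,t)$ for $0\le t\le1$.
Then
\[
f^{nk}(\tau_x(k+s))=\tau_{g^k(x)}(s)\qquad\text{for } s\ge0,
\]
and each path $\tau_x$ is constant or misses $Q$.

Every $\iota_k$ is injective. For suppose that $\iota_k$ is injective and
$\iota_{k+1}(x)=\iota_{k+1}(y)$. Then $g(x)=g(y)$. So the restrictions of
$\tau_x$ and $\tau_y$ to $[1,k+1]$ are lifts of the same path with the same
terminal point. They are therefore equal. Thus $\phi(x)=\phi(y)$ and
$x=y$.

We now choose $\eta$. Let $\ze_1=\min\{\ze/3,\delta\}$. Take $N$ from
Lemma~\ref{lemma:shrink} for the number $\ze_1/2$. Then take
$\eta<\min\{\ze,\delta\}$ from that lemma for the number $\ze_1/(2N)$. We
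claim that $\diam\tau_x([0,m])<\ze_1$ for all $x$ and all integers $m$.
Each set $\tau_x([k,k+1])$ has diameter less than $\ze_1/(2N)$, which
gives the claim for $m\le N$. If $m>N$, then $f^{nN}$ maps
$\tau_x([N,m])$ to $\tau_{g^N(x)}([0,m-N])$, which is small by induction.
So $\tau_x([N,m])$ has diameter less than $\ze_1/2$, and the claim follows.

The claim and Lemma~\ref{lemma:shrink} imply that
$\diam\tau_x([k,\infty))\to0$ uniformly in $x$. So the maps $\iota_k$
converge uniformly to a map $\iota\co H\to J$ with
$f^n\circ\iota=\iota\circ g$. It fixes $Q_J$ and is homotopic to the
inclusion in $S^2\setminus Q_F$. We put $\tau_x(\infty)=\iota(x)$.

We next show that the fibers of $\iota$ are connected. Suppose that
$\iota(x)=\iota(y)$, and let $x_k=g^k(x)$ and $y_k=g^k(y)$. The paths
$\tau_{x_k}$ and $\tau_{y_k}$ have the same terminal point, so both lie in
$B(x_k,\ze)$. If $x_k$ satisfies (b) for all $k\ge k_0$, then $\tau_x$ and
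$\tau_y$ are constant on $[k_0,\infty]$. In this case
$\iota_{k_0}(x)=\iota_{k_0}(y)$, and so $x=y$.

Otherwise $x_k$ satisfies (a) for infinitely many $k$. For such a $k$, let
$B$ be a chart which contains $B(x_k,\ze)$, and let $v$ be its center. The
connected set $\tau_x([k,\infty])\cup\tau_y([k,\infty])$ lies in one
component $B'$ of $f^{-nk}(B)$, and $B'$ contains just one preimage $v'$ of
$v$. Lift the radial segments from $x_k$ and $y_k$ to $v$. We get arcs or
points $\alpha,\beta\subseteq B'\cap f^{-nk}(H)$ which join $\iota_k(x)$
and $\iota_k(y)$ to $v'$. Their points other than $v'$ have valence 2 in
$f^{-nk}(H)$ and are not in $Q$. Since the graph $\iota_k(H)$ has no leaves
outside $Q$, it contains $\alpha\cup\beta$. So
$C_k=\iota_k^{-1}(\alpha\cup\beta)$ is a continuum in $H$ which contains
$x$ and $y$. Moreover $\diam\iota_k(C_k)\le\diam B'\to0$. A Hausdorff limit
of a subsequence of the sets $C_k$ is therefore a continuum which contains
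$x$ and $y$ and on which $\iota$ is constant.

Remove from $H$ the fibers which contain vertices. Finitely many open arcs
remain. Since the fibers are connected, $\iota$ maps these to disjoint open
arcs. Thus $\iota(H)$ is a graph, and hence an $f^n$-invariant skeleton.
By (L) its core is also $f^n$-invariant.
\end{proof}

The third lemma says that skeleta exist and that they can be pushed into
their preimages.

\begin{lemma}\label{lemma:push}
There is a skeleton. If $H$ is a skeleton and $\ze>0$, then for every
sufficiently large $n$ there is a continuous map $r\co H\to f^{-n}(H)$
which fixes $Q_J$ and moves every point less than $\ze$.
\end{lemma}
\begin{proof}
Since $J$ is arcwise connected, it contains a graph $H\supseteq Q_J$.
Suppose that $p,q\in Q_F$ are joined by a path $\gamma$ which misses $H$.
By (T1) some simple closed curve $\sigma\subseteq J$ separates them. After
adding an arc in $J$ to $H$ and choosing $\gamma$ again, we may assume that
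$H$ meets $\sigma$. Only finitely many components of $\sigma\setminus H$
meet $\gamma$. Let $H'$ be the union of $H$ and these components, and let
$H''$ be the union of $H$ and the others. The set $H'\cap H''=H$ is
connected, $H'\cup H''$ separates $p$ from $q$, and $H''$ does not. By
Janiszewski's theorem the graph $H'$ separates $p$ from $q$. Finitely many
such steps produce a skeleton.

Now let $H$ be any skeleton. In each face choose a point. Take the point
of $Q$ if the face has one, and otherwise take any point outside the meager
set $\bigcup_nf^n(H)$. Let $C$ be the set of chosen points. Then $H$ misses
$f^{-n}(C)$ for every $n$. For each face choose a characteristic map $\chi$
on $\overline{\bbD}$ with $\chi(0)\in C$. Each face of $f^{-n}(H)$ has a
characteristic map $\chi'$ with $f^n(\chi'(z))=\chi(z^k)$ for some $\chi$
and $k$. Radial projection in these coordinates retracts
$S^2\setminus f^{-n}(C)$ to $f^{-n}(H)$. Let $r$ be the restriction of this
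retraction to $H$. A point $x\in H$ is joined to $r(x)$ by a lift of a
radial path which runs outward from $f^n(x)\in J$. Since $A\subseteq C$ and
$J$ misses a neighborhood of $A$, these radial paths form an equicontinuous
family in a compact subset of $S^2\setminus A$. Now apply
Lemma~\ref{lemma:shrink}.
\end{proof}

For rational maps the fourth lemma is contained in
\cite[Theorem 1.1]{cgz2}, and for the maps of Bonk and Meyer it is
essentially in \cite[Chapter 15]{bm}. We give a short proof for all
expanding maps. A perturbation of a graph may split its vertices, and so we
begin with a skeleton whose vertices are already split as far as possible.

\begin{lemma}\label{lemma:iterate}
For every sufficiently large $n$ there is a reduced skeleton $\Gamma$ with
$f^n(\Gamma)\subseteq\Gamma$.
\end{lemma}
\begin{proof}
Call a point of a skeleton \emph{essential} if it is a branch point or a
point of $Q$. A reduced skeleton with first Betti number $b$ has at most
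$2b-2+|Q|$ branch points. Fix a value of $b$ which occurs. Among the
reduced skeleta with this Betti number, let $H$ be one with the largest
number of essential points. Choose $\ze$ so that every $x\in H$ satisfies
condition (a) of Lemma~\ref{lemma:close}, and take $\eta$ from that lemma.

Triangulate $H$ so that the essential points are vertices and no edge has
both ends in $Q$. Divide every edge $e$ into three closed arcs, and let
$m_e$ be the middle one. For a vertex $v$, let $S_v$ be the union of those
arcs which contain $v$. If the triangulation is fine enough, then for every
edge $e=vw$ the tree $S_v\cup m_e\cup S_w$ lies in an open disk $B_e$ of
diameter less than $\eta$ with $B_e\cap Q\subseteq\{v,w\}$. Choose open
disks $B_v\supseteq S_v$ such that $B_v\cap Q\subseteq\{v\}$ and
$B_v\subseteq B_e$ whenever $v\in e$. For large $n$, Lemma~\ref{lemma:push}
gives a map $r\co H\to f^{-n}(H)$ fixing $Q_J$ such that
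$r(S_v)\subseteq B_v$ and $r(m_e)\subseteq B_e\setminus Q$, and such that
any two of the sets $S_v$, $m_e$ which are disjoint have disjoint images.

For every edge $e=vw$ choose an arc $a_e\subseteq r(m_e)$ which joins
$r(S_v)$ to $r(S_w)$ and meets these sets only at its ends. For every
vertex $v$ choose a minimal tree or point $T_v\subseteq r(S_v)$ which
contains the ends of the arcs $a_e$ that lie in $r(S_v)$, and which
contains $v$ if $v\in Q$. Let $H'$ be the union of all the $T_v$ and $a_e$.
Collapsing each $T_v$ to a point gives a copy of $H$, so $H'$ is a graph
with Betti number $b$. Its leaves are in $Q$. There is a map $H\to H'$
which takes each edge $e$ into $B_e$, and such a map is homotopic to the
inclusion in $S^2\setminus Q_F$. So $H'$ is a reduced skeleton.

If $v$ is essential in $H$, then $T_v$ contains an essential point of $H'$.
By the maximality of $H$ it contains exactly one, and $H'$ has no others.
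Hence for every $v$ the union of $T_v$ and the arcs $a_e$ attached to it is
a star with one arm for each edge at $v$, centered at $v$ if $v\in Q$. So
there is a homeomorphism $\phi\co H\to H'$ fixing $Q_J$ such that
$\phi(v)\in T_v$ and $\phi(e)\subseteq B_e$ for all $v$ and $e$.

It remains to construct a homotopy rel $Q$ from the inclusion to $\phi$.
Keep $Q_J$ fixed, and move every other vertex $v$ to $\phi(v)$ within
$B_v$. If $e$ has no end in $Q$, extend over $e$ within $B_e$. If $e=qw$
with $q\in Q$, identify $(B_e,q)$ with $(\bbC,0)$. Choose continuous
logarithms of $x$ and $\phi(x)$ for $x\in e\setminus\{q\}$ whose values at
$w$ are the ends of a lift of the track of $w$. Interpolate linearly
between the logarithms, and adjust the result near $w$ to agree with the
given track. This homotopy extends continuously to $q$. Every track lies in
some $B_e$, and so Lemma~\ref{lemma:close} applies.
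\end{proof}

\subsection*{The union of the images}
Fix $n$ and $\Gamma$ as in Lemma~\ref{lemma:iterate}. For $0\le j<n$ the
set $\Gamma_j=f^j(\Gamma)$ is a subcontinuum of $f^{-(n-j)}(\Gamma)$. So it
is a graph, and its leaves are in $Q$ by (L). It meets $\Gamma$ in $Q_J$.
Let
\[
K=\Gamma_0\cup\dots\cup\Gamma_{n-1}.
\]
Then $K\subseteq J$ is arcwise connected and $f(K)\subseteq K$. Let $Z$ be
the union of $Q_J$ and the set of points of $K$ which have no neighborhood
in $K$ that is an open arc. Thus $Z$ is compact and $K\setminus Z$ is a
1-manifold. The fifth lemma shows that $Z$ is thin.

\begin{lemma}\label{lemma:wild}
The set $Z$ is totally disconnected, and $f(Z)\subseteq Z$.
\end{lemma}
\begin{proof}
Suppose that $Z$ contains a nondegenerate continuum $C$. If $C$ is not
contained in a given closed set, then it has a nondegenerate subcontinuum
which misses that set. Using this finitely many times, we may assume that
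$C$ misses $Q$ and the vertices of all the graphs $\Gamma_j$, and that each
$\Gamma_j$ either contains $C$ or misses $C$. Then $C$ is an arc. Near an
interior point of $C$, every $\Gamma_j$ which contains $C$ coincides with
$C$. So $K$ coincides with $C$ there, contrary to $C\subseteq Z$.

Now suppose that $x\in K$ and $f(x)\notin Z$. Then $x\notin Q$, and $x$ is
not a critical point. So $f$ embeds a neighborhood of $x$ in $K$ into an
open arc. Also $x$ is an interior point of an arc in some $\Gamma_j$. Hence
$x\notin Z$.
\end{proof}

Call a set \emph{admissible} if it is a union of finitely many disjoint
small closed disks, each of which meets $Z$, and it contains $Z$ in its
interior. Since $Z$ is compact and totally disconnected, there are
admissible sets whose disks have arbitrarily small diameters. Each disk of
an admissible set contains at most one point of $Q$, and such a point is an
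interior point and belongs to $Q_J$. So the components of the iterated
preimages of an admissible set are closed disks. The sixth lemma provides
an isolating neighborhood of $Z$.

\begin{lemma}\label{lemma:isolate}
There are an admissible set $V_0$ with $K\cap\partial V_0$ finite and a
union $V_1$ of components of $f^{-1}(V_0)$ such that
$Z\subseteq V_1\subseteq\intr V_0$.
\end{lemma}
\begin{proof}
If $U$ is admissible, let $U^{(k)}$ be the union of the components of
$f^{-k}(U)$ which meet $Z$. Since $f(Z)\subseteq Z$, the set $U^{(k+1)}$ is
a union of components of $f^{-1}(U^{(k)})$. By Lemma~\ref{lemma:shrink} we
can choose $U$ so that all the disks of all the sets $U^{(k)}$ are small.
Choose an admissible set $U_0\subseteq\intr U$, and choose $m\ge1$ with
$U^{(m)}\subseteq\intr U_0$. By enlarging the disks of $U_0$ slightly,
choose admissible sets $U_1,\dots,U_{m-1}\subseteq U$ with
$U_{j-1}\subseteq\intr U_j$. Let
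\[
Y=\bigcap_{j=0}^{m-1}U_j^{(j)}\qquad\text{and}\qquad
Y'=\bigcap_{j=0}^{m-1}U_j^{(j+1)}.
\]
Then $Y'$ contains $Z$, and it is an open and closed subset of $f^{-1}(Y)$.
We have $U_{j-1}^{(j)}\subseteq\intr U_j^{(j)}$ for $1\le j<m$, and
$U_{m-1}^{(m)}\subseteq\intr U_0$. Hence $Y'\subseteq\intr Y$.

Choose a compact subsurface $M\subseteq Y$ with $Y'\subseteq\intr M$. Its
boundary misses $Z$, and so by general position we may assume that
$K\cap\partial M$ is finite. Each boundary curve of $M$ bounds a small disk
in $U_j^{(j)}$ for every $j$. It bounds only one small disk, and so that
disk lies in $Y$. After adding these disks to $M$, we may assume that $M$
is a union of disjoint small closed disks. Let $V_0$ be the union of those
which meet $Z$, and let $V_1=V_0^{(1)}$. A component of $V_1$ is a
connected subset of $f^{-1}(Y)$ which meets $Z$. So it lies in
$Y'\subseteq\intr M$, and hence in $\intr V_0$.
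\end{proof}

For $k\ge0$ define sets $V_{k+1}$ and $W_k$ inductively by
\[
V_{k+1}=f^{-1}(V_k)\cap V_1\qquad\text{and}\qquad
W_k=f^{-1}(V_k)\setminus V_1.
\]
Each is a union of components of $f^{-(k+1)}(V_0)$. So each is a finite
union of disjoint closed disks, and the diameters of these disks tend to 0
as $k\to\infty$. By induction $Z\subseteq V_{k+1}\subseteq\intr V_k$. The
sets $W_k$ decrease and \emph{all of them lie in the compact set $W_0$,
which misses $V_1$}. Since $f(K)\subseteq K$, the sets $K\cap\partial V_k$
and $K\cap\partial W_k$ are finite. The set $\Lambda=\bigcap_kV_k$ consists
of the points whose orbits stay in $V_1$. It is a compact totally
disconnected subset of $J$.

The last lemma replaces $K\cap V_L$ by a locally invariant forest. Here a
forest is a finite disjoint union of finite trees and points.

\begin{lemma}\label{lemma:forest}
Let $L\ge0$, $V=V_L$, $V'=V_{L+1}$ and $T=Q_J\cup(K\cap\partial V)$. There
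is a forest $X\subseteq J\cap V$, each component of which meets $T$, with
the following properties.
\begin{enumerate}
\item $T\subseteq X$ and $X\setminus V'\subseteq K$.
\item $f(X\cap V')\subseteq X$.
\item For $i\in\{0,1\}$, two points of $f^{-i}(T)$ which lie in one
component of $f^{-i}(K\cap V)$ lie in one component of $f^{-i}(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T'=V'\cap f^{-1}(T)$. This finite set contains $T\cap V'=Q_J$, the set
$K\cap\partial V'$ and the critical points in $V'$. Let $\cE$ be the set of
components of $K\cap(\intr V\setminus V')$. It is a finite set of open arcs
with ends in $T\cup T'$. For $\cS\subseteq\cE$ and a compact set $Y$ with
$T\subseteq Y\subseteq V$, define compact sets
\[
\Phi_\cS(Y)=T\cup\bigcup_{e\in\cS}e\cup\bigl(V'\cap f^{-1}(Y)\bigr)
\qquad\text{and}\qquad X_\cS=\bigcap_{k\ge0}\Phi_\cS^k(V).
\]
So $X_\cS$ consists of $\Lambda$ and the points of $V$ whose orbits, on
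first leaving $V'$, lie in $T$ or in an arc of $\cS$. We have
$\Phi_\cS(X_\cS)=X_\cS\subseteq J$ and $K\cap V\subseteq X_\cE$. Also
\[
X_\cS\cap V'=V'\cap f^{-1}(X_\cS)\qquad\text{and}\qquad
X_\cS\cap\partial V'\subseteq T'.
\]
Near any point outside $\Lambda$, the set $X_\cE$ is a finite union of arcs
and points, and the arcs meet only at their ends. Hence $X_\cE$ has empty
interior, and by (T2) every subcontinuum of $X_\cE$ is arcwise connected.

Say that a compact set $Y$ with $T\subseteq Y\subseteq X_\cE$ is
\emph{spanning} if any two points of $T$ in one component of $X_\cE$ lie in
one component of $Y$.

\emph{Claim 1. If $Y$ is spanning, then two points of $f^{-1}(T)$ in one
component of $f^{-1}(X_\cE)$ lie in one component of $f^{-1}(Y)$.}

Let $C'$ be that component, and let $D'$ be the disk of $f^{-1}(V)$ which
contains it. Let $C$ be the component of $X_\cE$ which contains $f(C')$,
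and let $C_0$ be the component of $Y$ which contains $C\cap T$. The claim
is clear if $f$ maps $D'$ homeomorphically onto $D=f(D')$. Otherwise this
map has a single branch value $q\in Q_J$. If $q\in C$, then $q\in C_0$, and
so $D'\cap f^{-1}(C_0)$ is connected. Suppose that $q\notin C$. Since $K$
is arcwise connected and is not contained in $D$, some arc in $K\cap D$
joins $q$ to $\partial D$ and meets $\partial D$ only at its end. This arc
lies in $X_\cE$, so it misses $C$. The covering is trivial over its
complement in $D$. The set $C'$ lies in one sheet, and the lift of $C_0$ to
that sheet contains both points. This proves Claim 1.

Choose a minimal set $\cS\subseteq\cE$ such that $X_\cS$ is spanning.

\emph{Claim 2. Every simple closed curve in $X_\cS$ lies in $V'$.}

If not, then some simple closed curve in $X_\cS$ contains an arc
$e\in\cS$, and so $X_\cS\setminus e$ is spanning. Let
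$\cS'=\cS\setminus\{e\}$. We show that if $Y$ is spanning, then so is
$\Phi_{\cS'}(Y)$. Join two points of $T$ which are in one component of
$X_\cE$ by an arc in $X_\cS\setminus e$, and cut this arc at the points of
$T'$. A piece whose interior misses $V'$ lies in $\Phi_{\cS'}(Y)$. Any
other piece lies in $V'\cap f^{-1}(X_\cE)$ and has its ends in $T'$. By
Claim 1 these ends lie in one component of $V'\cap f^{-1}(Y)$. So
$\Phi_{\cS'}(Y)$ is spanning.

Since $\Phi_{\cS'}(X_\cS)=X_\cS\setminus e$, the sets
$\Phi_{\cS'}^k(X_\cS)$ form a decreasing sequence of compact spanning sets.
Their intersection is spanning and lies in $X_{\cS'}$. This contradicts the
minimality of $\cS$ and proves Claim 2.

\emph{Claim 3. There is no simple closed curve in $X_\cS$.}

Say that a point $x\notin X_\cS$ is \emph{enclosed} if it lies in an open
disk $\Delta\subseteq V$ bounded by a simple closed curve
$\sigma\subseteq X_\cS$. If Claim 3 is false, then there is such a point,
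because $X_\cS$ has empty interior. By Claim 2 we have $\sigma\subseteq V'$,
and hence $\Delta\subseteq V'$. So $x\in V'$ and $f(x)\notin X_\cS$. The
open set $f(\Delta)\subseteq V$ has its frontier in the locally connected
continuum $f(\sigma)\subseteq X_\cS$. Thus $f(\sigma)$ separates $f(x)$ from
$S^2\setminus V$, and (T1) shows that $f(x)$ is enclosed. By induction the
orbit of $x$ stays in $V'$. So $x\in\Lambda\subseteq X_\cS$, a
contradiction. This proves Claim 3.

By Claim 3, two points are joined by at most one arc in $X_\cS$. Let $X$ be
the union of $T$ and all arcs in $X_\cS$ with both ends in $T$. This is a
spanning forest. It satisfies condition 1, and it satisfies condition 3 by
Claim 1. To verify condition 2, let $x\in X\cap V'$. If $x\in T'$, then
$f(x)\in T$. Otherwise $x$ lies in an arc $\beta\subseteq X\cap V'$ which
meets $T'$ exactly in its two ends. The path $f|_\beta$ lies in $X_\cS$ and
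is locally injective on the interior of $\beta$. Since $X_\cS$ contains no
simple closed curve, this path is injective. So $f(\beta)$ is an arc with
both ends in $T$, and $f(x)\in X$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
We can now state and prove the main theorem.

\begin{thm}\label{thm:main}
Let $f$ be a Thurston map which is B\"ottcher expanding or expanding in the
sense of Bonk and Meyer, and let $J$ be its Julia set. Let $Q$ be a finite
set with $P_f\subseteq Q$ and $f(Q)\subseteq Q$.
\begin{enumerate}
\item There is a finite connected graph $G_J\subseteq J$ such that
$f(G_J)\subseteq G_J$, $Q\cap J\subseteq G_J$, and each face of $G_J$
contains at most one point of $Q$.
\item The map $f$ is the subdivision map of a finite subdivision rule whose
vertices include $Q$. Its 1-skeleton is the union of $G_J$ and one ray from
each point of $Q\setminus J$.
\end{enumerate}
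\end{thm}

We first describe the plan and the order of the choices. Replacing
$K\cap V_L$ by the forest of Lemma~\ref{lemma:forest} gives a skeleton $H$
which is invariant under $f$ except on $W_L$. There we move $H$ slightly
into $f^{-1}(H)$ and apply Lemma~\ref{lemma:close} with $n=1$. The forest
becomes more complicated as $L$ grows, but this does no harm. Outside $V_1$
the skeleton is $K$, whatever $L$ is, and so condition (a) holds. In $V_1$
nothing has to move, and so condition (b) holds. This lets us choose $\ze$
first, then $\eta$, and $L$ last.

\begin{proof}
Enlarging $Q$ by points of $J$ only strengthens the theorem, and so we may
use all of the notation above.

The compact set $K\setminus\intr V_1$ misses $V_2\supseteq Z$. So we can
choose $\ze>0$ with the following two properties. First,
$2\ze<\dist(V_1,W_0)$. Second, for every $x\in K\setminus\intr V_1$ the ball
$B(x,\ze)$ lies in a small open disk which misses $V_2\cup Q$ and which, in
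suitable coordinates, meets $K$ in a diameter. Take $\eta$ from
Lemma~\ref{lemma:close} for this $\ze$.

The set $K\cap\bigcap_kW_k$ is a compact totally disconnected subset of the
1-manifold $K\setminus V_1$. Cover it by the interiors of finitely many
disjoint arcs $I_j\subseteq K\setminus V_1$, each of which meets $W_0$ and
has diameter less than $\eta/3$. Choose $L\ge2$ so large that $K\cap W_L$ is
covered by the interiors of the arcs $I_j$, every disk of $W_L$ has
diameter less than $\eta/3$, and no disk of $W_L$ meets two of these arcs.

Take $T$ and $X$ from Lemma~\ref{lemma:forest}, and let
\[
H=(K\setminus\intr V_L)\cup X.
\]
The set $K\setminus\intr V_L$ is a compact subset of the 1-manifold
$K\setminus Z$ with finite frontier, and it meets $X$ in a finite set. Cut
an arc of $K$ with ends in $(K\setminus\intr V_L)\cup T$, or a simple closed
curve in $K$ which separates two points of $Q_F$, at the points of $T$. By
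condition 3 of Lemma~\ref{lemma:forest}, each piece in $V_L$ can be replaced
by an arc of $X$ in the same disk of $V_L$. These disks miss $Q_F$. It
follows that $H$ is connected and separates the points of $Q_F$. So $H$ is a
skeleton.

We have
\begin{equation}\label{eq:inv}
f(H\setminus W_L)\subseteq H.
\end{equation}
Indeed, if $x\in H\cap V_{L+1}$, then $x\in X$ and $f(x)\in X$. If
$x\in H\setminus(V_{L+1}\cup W_L)$, then $x\in K$ and
$f(x)\in K\setminus V_L$.

Let $N_j$ be the union of $I_j$ and the disks of $W_L$ which meet it. The
sets $N_j$ are disjoint and have diameter less than $\eta$. Since $H$
agrees with $K$ outside $V_1$, we have $N_j\cap H=I_j$. Cut $I_j$ at the
finitely many points where it meets $\partial W_L$. A piece whose interior
misses $W_L$ lies in $f^{-1}(H)$ by \eqref{eq:inv}. Any other piece lies in
$f^{-1}(K\cap V_L)$ and has its ends in $f^{-1}(T)$. By condition 3 of
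Lemma~\ref{lemma:forest}, these ends are joined by an arc of $f^{-1}(X)$ in
the same disk of $W_L$. Hence $N_j\cap f^{-1}(H)$ contains an arc $I_j'$
with the same ends as $I_j$.

Let $\phi$ map each $I_j$ homeomorphically onto $I_j'$, fixing its ends,
and let $\phi$ be the identity on the rest of $H$. Then $\phi$ is an
embedding of $H$, and $\phi(H)\subseteq f^{-1}(H)$ by \eqref{eq:inv}. Let
$h$ be the homotopy from the inclusion to $\phi$ along shortest spherical
geodesics. Its tracks have diameter less than $\eta$. A nonconstant track
starts in $J$ and stays within $2\ze$ of $W_0$, so it misses both $Q_F$ and
$Q_J\subseteq V_1$. Thus $h$ is a homotopy rel $Q$.

Let $x\in H$. If $x\notin V_1$, then $x$ satisfies condition (a) of
Lemma~\ref{lemma:close}, because $H$ agrees with $K$ outside $V_2$. If
$x\in V_1$, then $B(x,\ze)$ misses every $I_j$, and so $x$ satisfies
condition (b). Lemma~\ref{lemma:close} now gives a reduced skeleton $G_J$
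with $f(G_J)\subseteq G_J$. This proves statement 1.

Let $G$ be the union of $G_J$ and the rays $R_q$ for $q\in Q_F$. These rays
land in $Q_J$. So $G$ is a graph which contains $Q$, its leaves are in $Q$,
and $f(G)\subseteq G$. Let $\Sigma$ be the union of $Q$ and the set of
branch points of $G$. The image of a branch point is a branch point or a
critical value, so $f(\Sigma)\subseteq\Sigma$. Replace $\Sigma$ by
$G\cap f^{-k}(\Sigma)$ with $k$ large. It is still forward invariant. Every
face of $G$ has an arc of $G_J$ in its boundary, so by
Lemma~\ref{lemma:shrink} every face now has at least three points of
$\Sigma$ in its boundary.

Give $S^2$ the CW structure with 1-skeleton $G$ and vertex set $\Sigma$.
Since $P_f\subseteq\Sigma$, it pulls back under $f$ to a CW structure whose
open cells map homeomorphically onto open cells. The pullback is a
subdivision of the original structure because $G\subseteq f^{-1}(G)$ and
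$\Sigma\subseteq f^{-1}(\Sigma)$. These data form a finite subdivision rule
in the sense of \cite{fsr}, and its subdivision map is $f$. This proves
Theorem~\ref{thm:main}.
\end{proof}

One cannot ask in general that the 1-skeleton be a tree or a simple closed
curve. There is a Latt\`es map for which both are impossible
\cite{lattes}.

\section{Realizability up to isotopy}\label{sec:isotopy}

In this section $f$ is an arbitrary Thurston map. If its orbifold has
signature $(2,2,2,2)$, then $f$ is isotopic to a quotient of an affine map
of the plane, whose linear part we denote by $A_f$. We use two known
results.

The first is \cite[Theorem 2.1]{fpp}, whose main case is due to Bartholdi
and Dudko \cite[Theorem A]{bd}. If the signature is not $(2,2,2,2)$ and $f$
has no Levy cycle, then $f$ is isotopic to a B\"ottcher expanding map. The
same conclusion holds if the signature is $(2,2,2,2)$ and both eigenvalues
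of $A_f$ have absolute value greater than 1.

The second is \cite[Theorem 3.1]{fpp}. If $\pm1$ is an eigenvalue of $A_f$,
then $f$ is isotopic to a subdivision map. If $A_f$ has an eigenvalue of
absolute value less than 1, then no iterate of $f$ is isotopic to a
subdivision map.

\begin{thm}\label{thm:isotopy}
Let $f$ be a Thurston map which has no Levy cycle or whose orbifold has
signature $(2,2,2,2)$. The following are equivalent.
\begin{enumerate}
\item The map $f$ is isotopic to the subdivision map of a finite
subdivision rule.
\item Some iterate of $f$ is isotopic to the subdivision map of a finite
subdivision rule.
\item Either the signature is not $(2,2,2,2)$, or $A_f$ has no eigenvalue
of absolute value less than 1.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly statement 1 implies statement 2, and statement 2 implies statement
3 by the second result above. Assume statement 3. If the signature is
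$(2,2,2,2)$ and $A_f$ has an eigenvalue of absolute value 1, then this
eigenvalue is real because $\det A_f\ge2$. So the second result gives
statement 1. In every other case $f$ is isotopic to a B\"ottcher expanding
map, and Theorem~\ref{thm:main} applies.
\end{proof}

In particular, every map which satisfies the hypotheses of
\cite[Theorem 2.6]{fpp} is itself isotopic to a subdivision map.

\section{Cellular Markov partitions}\label{sec:markov}

A cellular Markov partition in the sense of \cite{bm} is a pair of cell
decompositions of $S^2$, one refining the other, such that $f$ maps every
closed cell of the finer one homeomorphically onto a cell of the coarser
one. The closed cells must be embedded. This amounts to a finite
subdivision rule whose 1-skeleton has no cut points and no loops.

\begin{thm}\label{thm:markov}
Let $f$ be a Thurston map which is expanding in the sense of Bonk and
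Meyer. Let $Q\supseteq P_f$ be finite and forward invariant. Then there is
an $f$-invariant graph without cut points which contains $Q$. Hence $f$ has
a cellular Markov partition.
\end{thm}
\begin{proof}
Let $G$ be an invariant graph which contains $Q$, as given by
Theorem~\ref{thm:main}. The sets $G_k=f^{-k}(G)$ form an increasing
sequence of invariant graphs. Let $G_\infty$ be their union. By
Lemma~\ref{lemma:shrink} the diameters of the faces of $G_k$ tend to 0. So
$G_\infty$ is dense, and we have the following.
\begin{itemize}
\item[($*$)] Two points of $G_\infty$ in a connected open set $O$ are joined
by an arc in $O\cap G_k$ for all large $k$.
\end{itemize}
To see this, join the points by a path in $O$ and take the union of the
boundaries of the closed faces of $G_k$ which meet the path.

We first remove the leaves in $Q$. Suppose that $q\in Q$ has period $m$ and
is a leaf of every $G_k$. Then its cycle contains no critical point, and
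each $G_k$ agrees with $G$ in some neighborhood of the cycle. Let $\psi$ be
the local inverse of $f^m$ which fixes $q$. Choose a chart $B$ centered at
$q$ on which all iterates of $\psi$ are defined and converge uniformly to
$q$. These iterates map $B\setminus G$ into $S^2\setminus G$. The set
$B\setminus G$ is connected. So by ($*$) there is an arc
$\beta\subseteq G_k\cap(B\setminus G)$, for some $k$, which joins a point
$x$ to $\psi(x)$.

Replace $\beta$ by a minimal subarc whose ends have the form $z$ and
$\psi^i(z)$ with $i\ge1$. Such a subarc exists because only finitely many
$i$ can occur and $\psi^i$ has no fixed point in $\beta$. By minimality the
arcs $\psi^j(\beta)$ for $j\ge0$ meet only at their ends. Thus
$b=\{q\}\cup\bigcup_{j\ge0}\psi^j(\beta)$ is a union of $i$ arcs which end
at $q$ and are otherwise disjoint from each other and from $G$. Since
$f^m(b)\subseteq b\cup G_k$, the set
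\[
G'=G_k\cup b\cup f(b)\cup\dots\cup f^{m-1}(b)
\]
is invariant. Near each point of the cycle it is a star with $i+1$ arms.
Outside any neighborhood of the cycle it agrees with a subgraph of some
$G_l$. So $G'$ is an invariant graph in which $q$ is not a leaf. We replace
$G$ by $G'$ and treat each cycle in $Q$ in this way. Every point of $Q$ is
preperiodic, and so for large $k$ no point of $Q$ is a leaf of $G_k$.

Now ($*$) with $O=S^2\setminus\{q\}$ shows that for large $k$ every
$q\in Q$ lies on a simple closed curve in $G_k$. Using ($*$) in pairs of
disjoint open sets and increasing $k$, we can join any two of these curves
by two disjoint arcs in $G_k$. Then no point separates two of these curves
in $G_k$. So after replacing $G$ by $G_k$, we may assume that $Q$ lies in a
maximal subgraph $G^\circ$ of $G$ without cut points.

We claim that $G^\circ$ is invariant. Suppose that $x\in G^\circ$ and that
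$f(x)$ lies in a component $Y$ of $G\setminus G^\circ$. By maximality, $Y$
has exactly one limit point in $G^\circ$. It lies in a face of $G^\circ$.
This face is a Jordan domain without critical values, and so its closure
lifts homeomorphically under $f$. Hence the component $Y'$ of $f^{-1}(Y)$
which contains $x$ is open in $f^{-1}(G)$ and has a single frontier point
$v$ there. The connected set $G^\circ\setminus\{v\}\subseteq f^{-1}(G)$ meets
$Y'$, so it lies in $Y'$. But it contains a point of $Q$, and $f(Q)$ misses
$Y$. This contradiction proves the claim.

Choose vertices in $G^\circ$ as in the proof of Theorem~\ref{thm:main}, with
enough of them that no edge is a loop. The closed faces of $G^\circ$ are
closed disks, and they lift homeomorphically. So this cell decomposition and
its pullback form a cellular Markov partition. This proves
Theorem~\ref{thm:markov}.
\end{proof}

\begin{thebibliography}{99}

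\bibitem{anosov} D. V. Anosov, \emph{Extension of zero-dimensional
hyperbolic sets to locally maximal ones}, Sb. Math. \textbf{201} (2010),
935--946.

\bibitem{bd} L. Bartholdi and D. Dudko, \emph{Algorithmic aspects of
branched coverings IV/V. Expanding maps}, Trans. Amer. Math. Soc.
\textbf{370} (2018), 7679--7714.

\bibitem{bm} M. Bonk and D. Meyer, \emph{Expanding Thurston Maps}, Math.
Surveys Monogr. 225, Amer. Math. Soc., 2017.

\bibitem{fsr} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Finite
subdivision rules}, Conform. Geom. Dyn. \textbf{5} (2001), 153--196.

\bibitem{subrat} J. W. Cannon, W. J. Floyd and W. R. Parry,
\emph{Constructing subdivision rules from rational maps}, Conform. Geom.
Dyn. \textbf{11} (2007), 128--136.

\bibitem{lattes} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Latt\`es
maps and finite subdivision rules}, Conform. Geom. Dyn. \textbf{14} (2010),
113--140.

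\bibitem{cgz1} G. Cui, Y. Gao and J. Zeng, \emph{Invariant graphs of
rational maps}, Adv. Math. \textbf{404} (2022); arXiv:1907.02870.

\bibitem{cgz2} G. Cui, Y. Gao and J. Zeng, \emph{Invariant graphs in Julia
sets and decompositions of rational maps}, arXiv:2408.12371.

\bibitem{dhs} D. Dudko, M. Hlushchanka and D. Schleicher, \emph{A canonical
decomposition of postcritically finite rational maps and their maximal
expanding quotients}, arXiv:2209.02800.

\bibitem{fj} F. T. Farrell and L. E. Jones, \emph{Markov cell structures
for expanding maps in dimension two}, Trans. Amer. Math. Soc. \textbf{255}
(1979), 315--327.

\bibitem{fpp} W. Floyd, W. Parry and K. M. Pilgrim, \emph{Expansion
properties for finite subdivision rules II}, Conform. Geom. Dyn.
\textbf{24} (2020), 29--50; arXiv:1908.07571.

\bibitem{ghmz} Y. Gao, P. Ha\"issinsky, D. Meyer and J. Zeng,
\emph{Invariant Jordan curves of Sierpi\'nski carpet rational maps},
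Ergodic Theory Dynam. Systems \textbf{38} (2018), 583--600.

\bibitem{kur} K. Kuratowski, \emph{Topology, Vol. II}, Academic Press,
1968.

\bibitem{nad} S. B. Nadler, Jr., \emph{Continuum Theory: An Introduction},
Marcel Dekker, 1992.

\bibitem{rees1} M. Rees, \emph{Persistent Markov partitions for rational
maps}, arXiv:1306.6166.

\bibitem{rees2} M. Rees, \emph{An awkward graph}, arXiv:1810.05008.

\bibitem{why} G. T. Whyburn, \emph{Analytic Topology}, Amer. Math. Soc.
Colloq. Publ. 28, 1942.

\end{thebibliography}

\end{document}
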